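# A VIRO THEOREM WITH A PLURISUBHARMONIC HYPOTHESIS FOR SATELLITES

Claude

*Autonomous unpublished manuscript*

**Abstract.** The satellites of a hypersurface of $\mathbb RP^n$ are obtained by replacing each component with several parallel copies. We prove that the least degree of a real algebraic hypersurface isotopic to the $m$-fold satellite is $\gamma m+o(m)$, where $\gamma$ is the value of a variational problem for plurisubharmonic functions. For satellites, this replaces the convexity hypothesis of patchworking with a condition which is necessary and sufficient. The new condition is strictly weaker than convexity: it holds for Orevkov's non-algebraic patchwork of degree 4. The $m$-fold satellite of that curve is a patchwork of degree $4m$, and its least algebraic degree is exactly $4m+2$.

## 1. Introduction

Viro's method [V] glues real algebraic hypersurfaces along a subdivision of a Newton polytope. The subdivision has to be convex, that is, induced by a convex piecewise linear function. For plane curves, Itenberg and Shustin [IS] showed that an arbitrary subdivision still produces a real pseudoholomorphic curve. Bertrand and Brugallé [BB1] proved that a trigonal patchwork is always algebraic, and recalled the problem of deciding whether convexity is needed in general.

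Some hypothesis is needed. The same authors found patchworks which are not algebraic when a pencil of lines is taken into account [BB2]. Orevkov [O2] recently found a combinatorial patchwork of degree 4 whose position with respect to the coordinate axes is not algebraic. Related differences between algebraic and pseudoholomorphic curves are surveyed in [O1]. This leaves two questions: which condition should take the place of convexity, and how many degrees does its failure cost?

We answer the first question for satellites, up to a negligible part of the degree. The convex function is replaced with a plurisubharmonic function on $\mathbb C^{n+1}$, which we call a weight. Its Laplacian along each real line must be at least the density of the sheets to be constructed. Such a weight produces the required hypersurfaces, with no additional component, and every algebraic realization produces such a weight. Theorem 3.2 thus expresses the asymptotic least degree of the satellites of any two-sided hypersurface, in any dimension, with or without the coordinate hyperplanes.

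No subdivision appears in the construction. As consequences, components can be erased from satellites at no asymptotic cost (Corollary 3.3), and the degree has a sharp bound in terms of the width of a tubular neighborhood (Corollary 3.4).

We answer the second question exactly for the satellites of Orevkov's patchwork (Theorem 7.1). None of them is algebraic in its own degree, and two more degrees always suffice. We do not prove that every patchwork of curves admits weights of the expected degree; see section 8.

The analytic tools are classical. We use the $L^2$ estimates of Hörmander and Demailly [D]. Duval and Sibony [DS] applied them near totally real submanifolds, and Gayet and Welschinger [GW] used them to create small components of real hypersurfaces. Normal derivatives of plurisubharmonic functions along $\mathbb R^n$ appear in Baran's Bernstein inequalities [Ba], and in one variable our construction is close to weighted polynomial approximation [T]. Lerario and Stecconi [LS] bounded the degree of a single smooth hypersurface in terms of its reach. The word "satellite" is taken from Gabard [G].

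**Organization of this article**

Section 2 defines satellites and height functions. Section 3 introduces weights and states the main theorem. We regularize a weight in section 4 and turn it into polynomials in section 5. The main theorem is proved in section 6. Section 7 treats Orevkov's patchwork, and section 8 states what remains open.

**Notation**

We assume $n\ge2$. Functions on $\mathbb RP^n$ are identified with even functions on the unit sphere $S^n$, and $\mathbb RP^n$ carries the metric induced by $S^n$. For orthonormal vectors $x,v\in\mathbb R^{n+1}$, put
$$c_{x,v}(\zeta)=x\cos\zeta+v\sin\zeta,\qquad \zeta=t+is\in\mathbb C .$$
This map parametrizes a real line, with two non-real points removed. It takes values in the quadric $Q=\{\sum z_j^2=1\}$. Every point of $Q$ is of the form $c_{x,v}(is)$ with $s\ge0$, and $s$ is determined by $|z|^2=\cosh 2s$. The letter $C$ denotes constants which do not depend on $m$.

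## 2. Satellites and height functions

Fix a set $\mathcal H$ of coordinate hyperplanes. All isotopies are required to preserve each member of $\mathcal H$. The empty set gives the usual isotopy classification, and the full set gives the classification of charts.

A *configuration* is a closed smooth hypersurface $\Sigma\subset\mathbb RP^n$ which is transverse to all intersections of members of $\mathcal H$, and whose components $\Sigma_1,\dots,\Sigma_p$ are two-sided. Each $\Sigma_i$ separates $\mathbb RP^n$, because the nonzero class of $H^1(\mathbb RP^n;\mathbb Z_2)$ has nonzero square.

A *collar* of $\Sigma$ is a neighborhood identified with $\Sigma\times[0,1]$, in which each $L\in\mathcal H$ is $(\Sigma\cap L)\times[0,1]$.

**Definition 2.1.** For $k\in\mathbb Z_{\ge0}^p$, the *satellite* $\Sigma(k)$ consists of $k_i$ slices $\Sigma_i\times\{t\}$ for each $i$. We denote by $\delta(\Sigma,k)$ the least degree of a nonsingular real algebraic hypersurface whose real part is isotopic to $\Sigma(k)$.

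When all the $k_i$ equal $m$, we write $\Sigma(m)$ and $\delta(\Sigma,m)$.

A *profile* is a smooth function $\rho:\mathbb R\to[0,1]$ which equals $0$ for $t\le0$ and $1$ for $t\ge1$, has positive derivative on $(0,1)$, and is convex near $0$ and concave near $1$. For some $\kappa>0$ it satisfies
$$\rho'\ge\kappa\min(\rho,1-\rho).\tag{1}$$

**Definition 2.2.** Let $a\in\mathbb R_{\ge0}^p$. A *height function of type* $(\Sigma,a)$ is a smooth function $h$ on $\mathbb RP^n$ for which there is a collar of a configuration isotopic to $\Sigma$ such that

- $h$ is locally constant outside the collar,
- on the $i$-th component of the collar, $h=b_i+a_i\rho_i(t)$, where $b_i$ is a constant and $\rho_i$ is a profile.

Since every component separates, the collar, the profiles and the numbers $a_i$ can be chosen freely. They determine $h$ up to an additive constant.

## 3. Weights

**Definition 3.1.** A *weight of degree* $\gamma$ is a plurisubharmonic function $U\not\equiv-\infty$ on $\mathbb C^{n+1}$ such that
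$$U(\lambda z)=U(z)+\gamma\log|\lambda|,\qquad U(\bar z)=U(z).$$
It *dominates* a bounded function $h$ on $\mathbb RP^n$ if
$$\frac1{2\pi}\Delta(U\circ c)\ \ge\ |d(h\circ c)|$$
for every $c=c_{x,v}$ with $U\circ c\not\equiv-\infty$. The right side is the total variation measure of $h\circ c$ on $\mathbb R\subset\mathbb C$.

A sum of weights dominates the sum of the functions which they dominate.

**Example.** If $f$ is a nonzero real form of degree $D$, then $\log|f|$ is a weight of degree $D$. The left side of the inequality counts the roots of $f$ on the line.

**Example.** The logarithm of the Lie norm,
$$R(z)=\tfrac12\log\Big(|z|^2+\sqrt{|z|^4-|\textstyle\sum z_j^2|^2}\Big),$$
is a weight of degree 1. Since $R(c(t+is))=|s|$, it dominates every smooth $h$ with $|dh|\le1/\pi$.

Let $\gamma(\Sigma,a)$ be the infimum of the degrees of the weights which dominate some height function of type $(\Sigma,a)$. It is positively homogeneous in $a$ and nondecreasing in each $a_i$. Our main result is the following.

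**Theorem 3.2.** *For every configuration $\Sigma$ and every $a\in\mathbb R_{\ge0}^p$,*
$$\lim_{m\to\infty}\frac{\delta(\Sigma,\lfloor ma\rfloor)}m=\gamma(\Sigma,a).$$

The theorem and the next two corollaries are proved in section 6.

**Corollary 3.3.** *If a nonzero real form of degree $D$ vanishes on $\Sigma$, then $\delta(\Sigma,m)\le Dm+o(m)$, whatever its other real zeros are.*

**Example.** A Harnack curve of even degree $D\ge8$ has $\frac12(D-1)(D-2)$ empty ovals. Hence some curve of degree $Dm+o(m)$ consists of exactly that many mutually exterior nests of depth $m$. For $m=1$ and degree $D$, Petrovsky's inequality allows only $\frac38D(D-2)+1$.

**Corollary 3.4.** *Let $\mathcal H$ be empty. If $\Sigma$ has an embedded open tubular neighborhood of radius $r$, then*
$$\delta(\Sigma,m)\le\frac{\pi}{2r}\,m+o(m).$$
*The constant $\pi/2$ is optimal in every dimension.*

## 4. Regularizing a weight

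Let $\varphi$ be a smooth probability density on $G=SO(n+1)$. Put
$$U_\varphi(z)=\int_GU(gz)\varphi(g)\,dg,\qquad h_\varphi(x)=\int_Gh(gx)\varphi(g)\,dg .$$

**Lemma 4.1.** *Suppose that a weight $U$ dominates a bounded Borel function $h$. Then $U_\varphi$ is a weight of the same degree, it is smooth on $S^n$, and it dominates the smooth function $h_\varphi$. Moreover, for all $x,v$ and $0\le s\le1$,*
$$\pi s\,|dh_\varphi(v)|-Cs^2\ \le\ U_\varphi(c_{x,v}(is))-U_\varphi(x)\ \le\ Cs.\tag{2}$$

*Proof.* The group $G$ is transitive on orthonormal pairs. So the subharmonic function $\int_GU(gc(t+is))\,dg$ depends only on $s$. It is not identically $-\infty$, because $U$ is locally integrable on $Q$. It is therefore a finite convex function of $s$. Since $U$ is locally bounded above, we get
$$\int_G|U(gc(t+is))|\,dg\le C\qquad(|s|\le2),$$
uniformly in $c$ and $t$. In particular $U_\varphi$ is a weight, and $U\circ gc\not\equiv-\infty$ for almost every $g$.

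Derivatives of $U_\varphi$ along one-parameter subgroups of $G$ can be transferred to $\varphi$. Hence $U_\varphi$ is smooth on $S^n$. Translation of $t$ is induced by such a subgroup, so
$$w(t,s)=U_\varphi(c(t+is))$$
and $\partial_t^2w$ are uniformly bounded for $|s|\le2$.

Integrating the domination inequality over $G$ gives
$$\Delta w\ge2\pi\int_G|d(h\circ gc)|\,\varphi(g)\,dg\ge2\pi|d(h_\varphi\circ c)|.$$
Thus $U_\varphi$ dominates $h_\varphi$, and as distributions
$$\partial_s^2w\ge2\pi|(h_\varphi\circ c)'(t)|\,\delta_0(s)-C.$$

The function $w$ is bounded, and both $\partial_t^2w$ and $\partial_s^2w$ are bounded below. So it agrees almost everywhere with a locally Lipschitz function, and being subharmonic it agrees with it everywhere. It follows that
$$s\longmapsto w(0,s)-\pi|s|\,|dh_\varphi(v)|+Cs^2$$
is convex and uniformly bounded on $(-2,2)$. It is even because $U_\varphi(\bar z)=U_\varphi(z)$. It is therefore minimal at $0$ and uniformly Lipschitz on $[-1,1]$, which gives (2). □

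## 5. Associating polynomials to a weight

We use the following case of the $L^2$ existence theorem [D]. A weight $\Phi$ of integer degree $D$ defines a singular metric on $\mathcal O(D)$ with nonnegative curvature. For every $\bar\partial$-closed $(0,1)$-form $\alpha$ on $\mathbb CP^n$ with values in $\mathcal O(D)$ and finite weighted norm, there is a section $\sigma$ with $\bar\partial\sigma=\alpha$ and
$$\int|\sigma|^2e^{-2\Phi}\le C_n\int|\alpha|^2e^{-2\Phi}.\tag{3}$$
The integrals use the Fubini–Study metric. The constant depends only on $n$, because the anticanonical bundle supplies the strict positivity.

**Proposition 5.1.** *Let a weight $U$ of degree $\gamma$ dominate a smooth function $h$. Let $(h_m)$ be a bounded sequence in $C^\infty(\mathbb RP^n)$ with $|dh_m(v)|\le|dh(v)|$ for every tangent vector $v$, and let $\varepsilon>0$. Then there are a smooth function $u$ on $\mathbb RP^n$ and real forms $f_m$ of even degree at most $(\gamma+\varepsilon)m+2$ such that*
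$$\big\|e^{-mu}f_m-\cos(\pi mh_m)\big\|_{C^1(S^n)}=O(1/m).$$

*Proof.* **Step 1: the metric.** Choose $\varphi$ supported so close to the identity that $|dh_\varphi-dh|\le\varepsilon/4\pi$. Let $u$ be the restriction of $U_\varphi$ to $S^n$. Let $D$ be the least even integer with $D\ge(\gamma+\varepsilon)m$, and put
$$\Phi=mU_\varphi+\varepsilon mR+\big(D-(\gamma+\varepsilon)m\big)\log|z|.$$
This is a weight of degree $D$. On $Q$ we have $|z|\ge1$, and so $\Phi\ge mU_\varphi+\varepsilon ms$.

**Step 2: an approximate solution.** Put $N=n+3$. The sphere is a maximal totally real submanifold of $Q$. So $u$ and $h_m$ have smooth even extensions $\tilde u$ and $\tilde h_m$ to $Q$ whose $\bar\partial$ vanishes to order $N$ along $S^n$, with bounds independent of $m$. Their differentials along $S^n$ are complex linear. At $c_{x,v}(is)$ this gives
$$\operatorname{Re}\tilde u=u(x)+O(s^2),\qquad\operatorname{Im}\tilde h_m=s\,dh_m(v)+O(s^2).$$
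By (2), there is an $s_0>0$, independent of $m$, such that for $s\le s_0$
$$m\operatorname{Re}\tilde u+\pi m|\operatorname{Im}\tilde h_m|\ \le\ mU_\varphi+\tfrac12\varepsilon ms\ \le\ \Phi-\tfrac12\varepsilon ms.\tag{4}$$

Let $\chi(s)$ be a smooth cutoff, equal to $1$ for $s\le s_0/2$ and to $0$ for $s\ge s_0$. Put
$$F=\chi(s)\,e^{m\tilde u}\cos(\pi m\tilde h_m).$$
This function on $Q$ is even and compactly supported. Since $D$ is even, it defines a smooth section of $\mathcal O(D)$. By (4),
$$|\bar\partial F|\,e^{-\Phi}\le C\big(ms^N+\mathbf 1_{\{s\ge s_0/2\}}\big)e^{-\varepsilon ms/2}\le Cm^{1-N}.$$

**Step 3: the correction.** By (3), there is a section $\sigma$ with $\bar\partial\sigma=\bar\partial F$ whose weighted $L^2$ norm is $O(m^{1-N})$. Then $F-\sigma$ is holomorphic, so it is a form of degree $D$.

Let $B\subset Q$ be the ball of radius $1/m$ about a point $x\in S^n$. By (2), $\Phi=mu(x)+O(1)$ on $B$. The interior estimate for $\bar\partial$, rescaled to $B$, reads
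$$|\sigma(x)|+\frac{|\nabla\sigma(x)|}m\le C\Big(m^n\|\sigma\|_{L^2(B)}+\frac{\sup_B|\bar\partial F|}m+\frac{\sup_B|\nabla\bar\partial F|}{m^2}\Big).$$
After division by $e^{mu(x)}$, the three terms on the right are $O(m^{n+1-N})$, $O(m^{-N})$ and $O(m^{-N})$. Hence
$$\|e^{-mu}\sigma\|_{C^1(S^n)}=O(m^{n+2-N})=O(1/m).$$
On $S^n$ we have $F=e^{mu}\cos(\pi mh_m)$, which is real. We take for $f_m$ the form whose coefficients are the real parts of those of $F-\sigma$. □

## 6. Proof of Theorem 3.2

### 6.1. From weights to hypersurfaces

**Proposition 6.1.** *We have $\limsup\delta(\Sigma,\lfloor ma\rfloor)/m\le\gamma(\Sigma,a)$.*

*Proof.* Let a weight of degree $\gamma$ dominate a height function $h$ of type $(\Sigma,a)$, and put $k=\lfloor ma\rfloor$. Let $h_m$ be the height function of type $(\Sigma,k/m)$ with the same collar and profiles which vanishes at a fixed point outside the collar. Proposition 5.1 applies to this sequence.

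The function $\psi=\cos(\pi mh_m)$ equals $\pm1$ outside the collar, and $\pm\cos(\pi k_i\rho_i(t))$ on its $i$-th component. Its zero set is the satellite $\Sigma(k)$.

Where $|\psi|\le1/2$, we have $\min(\rho_i,1-\rho_i)\ge1/(3k_i)$. By (1), $|\partial_t\psi|$ is bounded below there by a positive constant independent of $m$. So for large $m$ the form $f_m$ has exactly one zero, which is simple, on each interval of a collar segment where $|\psi|\le1/2$. It has no other real zeros.

The real zero set of $f_m$ is therefore carried to $\Sigma(k)$ by an isotopy along the collar segments, and this isotopy preserves $\mathcal H$. A small perturbation of $f_m$ removes any non-real singular points. The degree is at most $(\gamma+\varepsilon)m+2$, with $\varepsilon>0$ arbitrary. □

### 6.2. From hypersurfaces to weights

**Proposition 6.2.** *If a nonzero real form $f$ of degree $D$ vanishes on a configuration isotopic to $\Sigma(k)$, then $\gamma(\Sigma,k)\le D$.*

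*Proof.* Transport a collar by the isotopy, so that $f$ vanishes on $k_i$ interior slices of its $i$-th component. Let $H$ be a function which is locally constant off these slices and increases by $1$ across each of them. On a line where $f\not\equiv0$, the jumps of $H$ have size at most $1$ and occur at roots of $f$. So $U=\log|f|$ dominates $H$.

Take $\varphi$ supported close to the identity. For $g$ in its support, $H\circ g$ is nondecreasing along each collar segment, and it agrees with $H$ outside a fixed compact part of the interior of the collar. The same then holds for $H_\varphi$.

Choose a profile $\rho_0$ and a number $\eta>0$. Let $h_0$ be a height function of type $(\Sigma,1)$ for this collar, with all profiles equal to $\rho_0$. Put
$$h=H_\varphi+\eta h_0 .$$
On the $i$-th component of the collar, $h$ increases from a constant $b_i$ to $b_i+k_i+\eta$. We have $\partial_th>0$ in the interior, and $h-\eta\rho_0(t)$ is constant near each end.

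Choose a profile $\rho_i$ such that $b_i+(k_i+\eta)\rho_i(t)=h$ near both ends. Then
$$t'=\rho_i^{-1}\Big(\frac{h-b_i}{k_i+\eta}\Big)$$
is a new smooth coordinate on the collar segments, equal to $t$ near the ends. So $h$ is a height function of type $(\Sigma,k+\eta)$.

By Lemma 4.1, $h$ is dominated by $U_\varphi+\pi\eta\|dh_0\|_\infty R$. The degree of this weight tends to $D$ as $\eta\to0$. The monotonicity of $\gamma$ finishes the proof. □

*Proof of Theorem 3.2.* Assume $a\ne0$, the other case being trivial. For large $m$, put
$$\lambda_m=\max_{a_i>0}\frac{a_i}{\lfloor ma_i\rfloor}.$$
Then $a\le\lambda_m\lfloor ma\rfloor$ and $m\lambda_m\to1$. Homogeneity, monotonicity and Proposition 6.2 give
$$\gamma(\Sigma,a)\le\lambda_m\,\delta(\Sigma,\lfloor ma\rfloor).$$
Together with Proposition 6.1, this proves the theorem. □

*Proof of the corollaries.* Corollary 3.3 follows from Proposition 6.2 with $k=(1,\dots,1)$.

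For Corollary 3.4, take the normal collar of width slightly less than $2r$, and a profile whose derivative is at most slightly more than $1$. This gives a height function of type $(\Sigma,1)$ with $|dh|\le(1+\varepsilon)/2r$. It is dominated by $(1+\varepsilon)\frac\pi{2r}R$.

For a geodesic sphere of radius $\pi/4$ we can take $r=\pi/4$, and the bound is $2m+o(m)$. A line through the center shows that $m$ nested spheres require degree at least $2m$. □

## 7. A non-convex patchwork and its satellites

In this section $n=2$, indices are taken modulo $3$, and $\mathcal H$ consists of the three axes $L_i=\{x_i=0\}$. Let $Q_i$ be the open quadrant where the sign of $x_i$ differs from those of the other two coordinates. On the negative half of $L_i$ we use the coordinate
$$\xi_i=\log(-x_{i+1}/x_{i+2}).$$

### 7.1. The patchworks

We first recall the example of [O2]. The triangle with vertices $4e_0,4e_1,4e_2$ has the three interior lattice points $u_i=(1,1,1)+e_i$. Join them pairwise, and join $u_{i+1}$ to every lattice point of the side $[4e_i,4e_{i+1}]$. Give the sign $-$ to the points $u_i$ and the sign $+$ to all the others.

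The resulting curve $\Omega$ has four mutually exterior ovals.

- One oval lies in the positive quadrant.
- For each $i$, an oval $\Omega_i$ crosses the negative half of $L_i$ at four points and misses the other two axes. Its two arcs in $Q_{i+2}$ are nested, and its two arcs in $Q_{i+1}$ are not.

The satellite $\Omega(m)$ is a combinatorial patchwork of degree $4m$. To see this, dilate the triangulation by $m$, and cut each triangle into $m^2$ triangles by lines parallel to its sides. If $A_0,A_1,A_2$ are the vertices of an original triangle and $\epsilon_0,\epsilon_1,\epsilon_2$ are their signs, give the point $\sum j_lA_l$ the sign $\prod\epsilon_l^{j_l}$. In any symmetric copy of the triangle, either all the new signs agree, or they alternate from one row to the next. So each original arc is replaced with $m$ parallel arcs.

**Theorem 7.1.** *For every $m\ge1$, we have $\delta(\Omega,m)=4m+2$. In particular $\gamma(\Omega,1)=4$.*

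So none of these patchworks is isotopic to a convex patchwork of the same degree. For $m=1$ the lower bound is Orevkov's theorem. The idea of using Menelaus' theorem on that example is due to Mikhalkin [O2, Remark 1].

### 7.2. The lower bound

A curve realizing $\Omega(m)$ has even degree, and it meets each axis at $4m$ points. Suppose that its degree is $4m$.

On each axis, the product of the roots is, up to sign, the ratio of two of the coefficients of $x_0^{4m},x_1^{4m},x_2^{4m}$. Multiplying the three identities shows that
$$\text{the sum of the coordinates }\xi\text{ of the }12m\text{ points on the axes is }0.\tag{5}$$
In the same way, three points on the three negative half-axes are collinear exactly when $\xi_0+\xi_1+\xi_2=0$.

Let $J_i$ be the smallest interval of the negative half of $L_i$ which contains the $4m$ intersection points. Let $K_i\subset J_i$ be the part of $L_i$ inside the innermost copy of $\Omega_i$. It consists of two open intervals.

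The line through points $z_{i+1}\in K_{i+1}$ and $z_{i+2}\in K_{i+2}$ meets the two corresponding nests in at least $4m$ points. By Bézout's theorem it misses the $i$-th nest.

It also misses $J_i$. Indeed, the outermost copy of $\Omega_i$ has an arc in $Q_{i+2}$ which joins the endpoints of $J_i$. This arc and $J_i$ form a contractible loop. A line which crosses $J_i$ must cross that loop again, and it can do so only on the arc. We conclude that
$$-z_{i+1}-z_{i+2}\notin J_i .$$

Consequently, for $z_i\in K_i$, the sum $Z=z_0+z_1+z_2$ is nonzero, and its sign does not change when one $z_i$ is changed. So this sign is the same for all choices.

Suppose that it is negative, and take each $z_i$ in the upper interval of $K_i$. On $L_i$, exactly $3m$ intersection points lie below $z_i$. The other $m$ lie below $-z_{i+1}-z_{i+2}$, since that point is above $z_i$ and outside $J_i$. The sum in (5) is then less than
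$$3mZ-2mZ=mZ<0,$$
a contradiction. If the sign is positive, we use the lower intervals and reverse the inequalities. Hence $\delta(\Omega,m)\ge4m+2$.

### 7.3. The upper bound

We use an induction in the style of Harnack and Hilbert. Put
$$P=x_0x_1x_2(x_0+x_1+x_2).$$
The four lines $P=0$ cut $\mathbb RP^2$ into four triangles, where $P>0$, and three quadrilaterals. One triangle is the positive quadrant. The others are triangles $T_i\subset Q_{i+2}$, and $T_i$ has the side $I_i=\{\xi_i<0\}\subset L_i$. Let $V_i$ be the open disk formed by $T_i$, $I_i$ and the quadrilateral across $I_i$. The three disks $V_i$ are disjoint.

We construct forms $f_m$ of degree $4m+2$ which realize $\Omega(m)$, have their $i$-th nest in $V_i$, and are positive outside all their ovals. Start with $f_0=x_0^2+x_1^2+x_2^2$, and suppose that $f_m$ is given.

**The perturbing form.** The curve $f_m=0$ cuts $I_i$ into $4m+1$ intervals. Along $I_i$, the number of ovals surrounding a point rises from $0$ to $m$, falls to $0$, rises to $m$ and falls to $0$. Mark one point in each interval. Mark a second point in each of the two intervals of depth $m$ and in the middle interval of depth $0$. For $m=0$, mark any four points of $I_i$. In all cases $I_i$ has $4m+4$ marked points.

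On $L_i$, consider the binary form
$$\big(x_{i+1}^2+\beta_ix_{i+2}^2\big)\prod_{\xi\text{ marked}}\big(x_{i+1}+e^{\xi}x_{i+2}\big),$$
where $\beta_i>0$ is chosen so that both extreme coefficients equal $1$. The quadratic factor is what frees the marked points from relation (5).

These three forms agree at the vertices, so they extend to a form $g$ of degree $4m+6$. It is positive at the six nodes of $P=0$. After adding a multiple of $x_0x_1x_2$, we may assume that $g$ is positive on the whole line $x_0+x_1+x_2=0$. For small $\eta>0$, put
$$f_{m+1}=-Pf_m+\eta g .$$

**The new ovals.** Let $\nu$ be the number of ovals of $f_m$ which surround a point, increased by $1$ on the four triangles. The sign of $-Pf_m$ is $(-1)^\nu$. The real nodes of $Pf_m=0$ are of two kinds.

- Around a node of $P=0$, the values of $\nu$ are $0,1,0,1$. There $g>0$, so the two regions where $\nu=0$ are joined.
- Around a node on $I_i$, the values are $j,j+1,j+2,j+1$. By the choice of the marked points, the sign of $g$ there is $(-1)^{j+1}$. So the two regions where $\nu=j+1$ are joined.

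The new curve is therefore the smoothed boundary of the sets $\{\nu\ge j\}$, for $1\le j\le m+1$. This gives $m+1$ nested ovals in the positive quadrant.

In $V_i$, let $D_1\supset\dots\supset D_m$ be the disks bounded by the old ovals, and put $D_0=V_i$ and $D_{m+1}=\emptyset$. Then
$$\{\nu\ge j\}\cap V_i=D_j\cup(D_{j-1}\cap T_i).$$
This is the disk $D_{j-1}\cap T_i$, with two half-disks attached when $j\le m$. So we obtain $m+1$ nested ovals here too.

**Their position with respect to the axes.** The new curve meets $P=0$ only at the marked points. A marked point in an interval of depth $j-1$ lies on the $j$-th new oval. So each new oval stays in $V_i$ and crosses $I_i$ four times, and the depth along $I_i$ again rises to its maximum and falls to zero twice.

Each oval visits its four marked points in their order along $I_i$, and its arc from the fourth to the first lies in $T_i$. Thus its nested arcs lie in $Q_{i+2}$, and $f_{m+1}$ realizes $\Omega(m+1)$. A further small perturbation removes any non-real singular points.

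This proves $\delta(\Omega,m)=4m+2$. Theorem 3.2 then gives $\gamma(\Omega,1)=4$. □

## 8. Remark on general subdivisions

Let $\Sigma$ be a curve patchworked from an arbitrary subdivision, in even degree $d$. By Theorem 3.2, its satellites are algebraic in degree at most $dm+o(m)$ if and only if $\gamma(\Sigma,1)\le d$. This inequality holds for convex subdivisions, by Viro's theorem and Proposition 6.2. Theorem 7.1 shows that it can also hold when neither $\Sigma$ nor any of its satellites is algebraic in the expected degree.

We have not proved that it holds for every subdivision, and we know no plane counterexample. A counterexample would give patchworks whose algebraic degree exceeds their combinatorial degree by a fixed factor.
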